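# The Tracy–Widom law for the smallest eigenvalue of a sample covariance matrix: all shapes and sharp tail conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an $M\times N$ matrix with independent standardized entries. We prove that the smallest eigenvalue of $XX^*$ has Tracy–Widom fluctuations whenever $M\to\infty$ and $N-M\to\infty$, at arbitrary rates, if the fourth moments are bounded. This answers a question of Feldheim and Sodin. For i.i.d. entries and $M\asymp N$, including nearly square matrices, we find the necessary and sufficient condition on the entry law. With an explicit correction to the centering, the condition $t^{8/3}\mathbb P(|X_{11}|>t)\to0$ suffices. No symmetry or regularity is assumed.

## 1. Introduction

Let $X$ be an $M\times N$ matrix, $M=M(N)<N$, with independent entries satisfying $\mathbb EX_{i\mu}=0$ and $\mathbb E|X_{i\mu}|^2=1$. The entries are either real ($\beta=1$) or complex with $\mathbb EX_{i\mu}^2=0$ ($\beta=2$). We always assume

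$$\lim_{K\to\infty}\ \sup_{N,i,\mu}\ \mathbb E|X_{i\mu}|^2\mathbf 1_{|X_{i\mu}|>K}=0. \tag{UI}$$

This is automatic for a fixed entry law. Let $\lambda_1\le\dots\le\lambda_M$ be the eigenvalues of $XX^*$, and put

$$y_k=\frac{(\sqrt N-\sqrt M)^2-\lambda_k}{(\sqrt N-\sqrt M)(M^{-1/2}-N^{-1/2})^{1/3}}.$$

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_\beta$ point process, so that $\mathfrak a_1$ has law $TW_\beta$.

### Previous results

- Feldheim and Sodin [FS] proved $y_1\Rightarrow TW_\beta$ for symmetric subgaussian entries, when $M\to\infty$ and $\limsup M/N<1$.
- For $M/N\to c\in(0,1)$, Pillai and Yin [PY] proved this for subexponential entries without symmetry. See also Wang [W].
- In the same regime, Bao, Lee and Xu [BLX] treated real i.i.d. entries that are symmetric, have a density positive at $0$, and have tail $c't^{-\alpha}+O(t^{-\alpha-\varrho})$ with $2<\alpha<4$ and $\varrho>0$. For $\alpha>8/3$ they obtain $TW_1$ after a deterministic shift. They identify this shift to leading order, and it is negligible for $\alpha>10/3$. For $\alpha\le 8/3$, Gaussian fluctuations appear.
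- For fixed $N-M$ the limit is different, and Tao and Vu [TV] proved its universality.

Feldheim and Sodin [FS, §V.2] asked whether $\limsup M/N<1$ can be relaxed to $N-M\to\infty$, as for Gaussian entries (cf. [BF]). To my knowledge this has remained open. Nor do I know of a necessary and sufficient condition at the lower edge. For the largest eigenvalue, such a condition is due to Ding and Yang [DY].

### New results

Set

$$\phi=\sqrt{M/N},\qquad \rho=1-\phi,\qquad d=M\rho,\qquad \sigma=(MN)^{-1/4}.$$

Then $\frac16\min(M,N-M)\le d\le\min(M,N-M)$. Define

$$\chi_{i\mu}=\frac1M\,\mathbb E\frac{|X_{i\mu}|^4}{1+\sigma^2|X_{i\mu}|^2},\qquad \chi=\frac1{MN}\sum_{i,\mu}\chi_{i\mu},\qquad \varepsilon=\max_{i,\mu}\chi_{i\mu},$$

$$\tau=M^{-1/2}\max_{i,\mu}\mathbb E|X_{i\mu}|^3\mathbf 1_{|X_{i\mu}|\le1/\sigma}.$$

**Theorem 1.** Suppose $M\to\infty$, $N-M\to\infty$ and $\varepsilon+\tau=o(d^{-1/3})$. Then for every fixed $k$,

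$$(y_j-d^{2/3}\chi)_{j\le k}\Rightarrow(\mathfrak a_j)_{j\le k}.$$

Bounded fourth moments give (UI), $\varepsilon=O(1/M)$ and $\tau=O(M^{-1/2})$. We therefore obtain the following, which contains the main theorem of [FS] and answers their question.

**Corollary 2.** If $M\to\infty$, $N-M\to\infty$ and $\sup\mathbb E|X_{i\mu}|^4<\infty$, then $(y_j)_{j\le k}\Rightarrow(\mathfrak a_j)_{j\le k}$ for every fixed $k$.

**Theorem 3.** Let the entries be copies of a fixed random variable $\xi$. Suppose $\liminf M/N>0$ and $N-M\to\infty$.

(a) $y_1\Rightarrow TW_\beta$ **if and only if**

$$(N-M)^{2/3}\,\mathbb E\big[|\xi|^2\min(1,|\xi|^2/N)\big]\to0. \tag{1.1}$$

If also $\limsup M/N<1$, then (1.1) is equivalent to $t^{10/3}\,\mathbb P(|\xi|>t)\to0$.

(b) If $t^{8/3}\,\mathbb P(|\xi|>t)\to0$, then $y_1-d^{2/3}\chi\Rightarrow TW_\beta$.

For example, (1.1) holds if $\mathbb E|\xi|^p<\infty$ for some $p\in(2,4)$ and $N-M=O(N^{3(p-2)/4})$. Part (b) extends the Tracy–Widom phase of [BLX] to general laws and makes the centering explicit. Their result at $\alpha=8/3$ shows that $o(d^{-1/3})$ in Theorem 1 cannot be replaced by $O(d^{-1/3})$.

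### Method

Besides standard inequalities, we use one external result. It is a special case of the edge convergence criterion of Bourgade and Huang [BH, Theorem 1.12].

**Theorem BH.** Let $\beta\in\{1,2\}$. Let $s_N(w)=b_N+\sum_k(\hat y_k-w)^{-1}$, with $b_N\in\mathbb R$ and finitely many random real points $\hat y_k$. Suppose that every moment of $|s_N(w)|$ is bounded in $N$, locally uniformly on $\mathbb C\setminus\mathbb R$. Suppose also that for every $n\ge0$, locally uniformly in $w,w_1,\dots,w_n\in\mathbb C\setminus\mathbb R$,

$$\mathbb E\Big[\Big(s_N(w)^2-w+\big(\tfrac2\beta-1\big)s_N'(w)\Big)\prod_js_N(w_j)+\frac2\beta\sum_j\Big(\partial_{w_j}\frac{s_N(w)-s_N(w_j)}{w-w_j}\Big)\prod_{l\ne j}s_N(w_l)\Big]\to0. \tag{1.2}$$

Then $\sum_k\delta_{\hat y_k}$ converges in law, in the vague topology, to the Airy$_\beta$ process.

We use a linearization in which every shape behaves like a problem of size $d$. At the lower edge, its deterministic approximation is stable under arbitrarily large entries; see (2.13). Since $d$ may grow arbitrarily slowly, we cannot lose factors $N^{o(1)}$, so we work with moments of individual resolvent entries instead of their maximum. Sections 3 and 4 bound the resolvent. Section 5 derives the loop equations with a sharp error, and Section 6 excludes outliers.

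Several ideas are borrowed: row sampling [TV], isolating large entries [A], the bootstrap in the spectral scale [BK], recursive moment estimates with a fourth-moment edge shift [LS], and lossless moment bounds from loop equations [BMP].

## 2. Notation and identities

In Sections 2–6 we assume $d\to\infty$ and one of the following.

- **(A)** $\phi\ge c_0>0$. Then $\varepsilon\to0$ by (UI). Put $L=1/\phi$.
- **(B)** $\phi\le1/2$ and $\varepsilon\le M^{-1/3}$. Put $L=\min(1/\phi,\log^2M)$.

After passing to subsequences, these cases cover both theorems. Let $Y=\sigma X$. We have

$$M\sigma^2=\phi,\qquad N\sigma^2=1/\phi,\qquad N\,\mathbb E\min(|Y_{i\mu}|^2,|Y_{i\mu}|^4)\le2\varepsilon,$$

and $\varepsilon\ge1/(2M)$ by Jensen's inequality. Define

$$\theta=\varepsilon+d^{-1/3},\qquad \delta=\varepsilon+\tau+M^{-1/2},$$

$$\mathcal D=\{z=E+\mathrm i\eta:\ -L\le E\le\theta^{1/2},\ \theta^{5/2}\le\eta\le1\},\qquad \mathcal D_0=\mathcal D\cap\{\eta\le\theta^{1/2}\}.$$

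Write $u=1/(d\eta)$. On $\mathcal D$ we have $1/d\le u\le\theta^{1/2}$ and $|1+\phi z|\le3$. Also $\theta\to0$ and $L\le\theta^{-o(1)}$.

We write $\|\cdot\|_p$ for the $L^p$ norm and $\|\cdot\|$ for the Euclidean or operator norm. Constants may depend on fixed parameters such as $p$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(\theta^D)$ for each fixed $D$, uniformly in $z$ and in the matrix indices.

An analytic matrix function $F$ on the upper half-plane is *Herglotz* if $\operatorname{Im}F\ge0$. Its integral representation gives

$$\|F'(z)\|\le\|\operatorname{Im}F(z)\|/\eta,\qquad\text{hence}\qquad \|F(z)\|\le e^{\operatorname{dist}(z,z')}\|F(z')\|, \tag{2.1}$$

where dist is hyperbolic distance.

### Linearization

Let $I$ and $J$ be the disjoint sets of row and column indices. Put $\zeta=\rho(\phi^{-1}+z)$, $W=YY^*/\rho$, $R=(W-\zeta)^{-1}$, and

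$$H=\begin{pmatrix}-\zeta&Y\\Y^*&-\rho\end{pmatrix},\qquad G=H^{-1}=\begin{pmatrix}R&RY/\rho\\Y^*R/\rho&-1/\rho+Y^*RY/\rho^2\end{pmatrix},\qquad \mathcal J=\begin{pmatrix}1&0\\0&-1\end{pmatrix}. \tag{2.2}$$

The function $G$ is Herglotz in $z$, and $G(\bar z)=G(z)^*$. The eigenvalues of $W$ are $\rho(\phi^{-1}+x_k)$, where $x_k=-d^{-2/3}y_k\ge-1/\phi$. Define

$$g=\frac1M\operatorname{tr}R=\frac1d\sum_k\frac1{x_k-z},\qquad q=(1+\phi z)g=\frac1d\sum_k\frac{1+\phi x_k}{x_k-z}-\frac\phi\rho, \tag{2.3}$$

$$A=2-\rho z-q,\qquad B=\rho+\phi g,\qquad Z=1-\tfrac12\rho z-q,\qquad P=1-gA. \tag{2.4}$$

Let $r=r(z)=\sqrt{-z}\,\sqrt{1-\rho^2z/4}$, with principal branches. The functions $g,q,-Z,-r$ are Herglotz, and $\operatorname{Im}q\le|\operatorname{Im}Z|$. Direct expansion gives

$$P=(g-1)^2+z+z(g-1)(1+\phi g),\qquad \frac{\partial P}{\partial g}=-2Z,\qquad Z^2=r^2+(1+\phi z)P. \tag{2.5}$$

### Minors

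For $S\subset I\cup J$, a superscript $(S)$ means that the indices in $S$ are deleted from $H$. All scalar parameters and normalizations stay unchanged. For $U$ disjoint from $S$, Schur's formula reads

$$(G^{(S)}_{UU})^{-1}=H_{UU}-H_{U\bullet}G^{(S\cup U)}H_{\bullet U}, \tag{2.6}$$

where $\bullet$ ranges over the remaining indices. Since $\partial_z\log\det H=-d\,g$, we have

$$g^{(S)}-g^{(S\cup U)}=-d^{-1}\partial_z\log\det (G^{(S)}_{UU})^{-1}.$$

Thus (2.1) yields

$$|g^{(S)}-g^{(S\cup U)}|\le|U|\,u\,\|G^{(S)}_{UU}\|\,\big\|\operatorname{Im}\big[(G^{(S)}_{UU})^{-1}\big]\big\|. \tag{2.7}$$

Deleting one index at a time gives $|g-g^{(S)}|\le|S|u$. From (2.2),

$$-\zeta-\sigma^2\operatorname{tr}G^{(S)}_{JJ}=A^{(S)}+\tfrac\phi d\big(|S\cap I|-|S\cap J|\big),\qquad \rho+\sigma^2\operatorname{tr}G^{(S)}_{II}=B^{(S)}. \tag{2.8}$$

For $v=Ge_a$, taking $\operatorname{Im}v^*Hv$ and $\operatorname{Re}v^*\mathcal JHv$ gives $\rho\eta\|v_I\|^2=\operatorname{Im}G_{aa}$ and $\rho\|v_J\|^2\le|G_{aa}|+\operatorname{Re}\zeta\,\|v_I\|^2$. Hence, on $\mathcal D$,

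$$\sigma^2\sum_b|G_{ba}|^2\le\tfrac\phi d|G_{aa}|+3u\operatorname{Im}G_{aa}. \tag{2.9}$$

The same bound holds for rows. Summing over $a$, and using (2.2) for the off-diagonal blocks, we get

$$\sigma^4\|G\|_{HS}^2\le\frac1{Nd}\sum_a|G_{aa}|+3u\operatorname{Im}(\phi g+q),\qquad \sigma^4\|G_{IJ}\|_{HS}^2=\sigma^4\|G_{JI}\|_{HS}^2=\phi u\operatorname{Im}q. \tag{2.10}$$

Both (2.9) and (2.10) also hold for minors.

### Deterministic estimates

Let $-L\le E\le1$ and $0<\eta\le1$. Either $|z|\le C$ or $\rho\ge1/2$. Therefore

$$2\operatorname{Re}r\,|\operatorname{Im}r|=\eta(1-\rho^2E/2)\asymp\eta(1+|z|).$$

Also $\operatorname{Re}r^2>0$ when $E\le-\eta$. It follows that

$$|r|^2\asymp|z|(1+|z|),\qquad |\operatorname{Im}r|\ge c\eta,\qquad |\operatorname{Im}r|\le C\eta(1+|z|^{-1/2})\ \text{ if }E\le-\eta. \tag{2.11}$$

In particular, $|\operatorname{Im}r|\le C(\eta^{1/2}+\theta^{1/4})$ on $\mathcal D$.

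If two numbers $Z,r$ in the lower half-plane satisfy $Z^2=r^2+e$, then factoring $e=(Z-r)(Z+r)$ gives

$$|Z-r|\le\frac{|e|}{|\operatorname{Im}r|},\qquad |\operatorname{Im}Z|\le|\operatorname{Im}r|+\min\Big(|e|^{1/2},\frac{|e|}{|r|}\Big). \tag{2.12}$$

Finally, put $A_0=1-\rho z/2+r$ and $B_0=\rho+\phi/A_0$. Since $\operatorname{Re}r>0$, we have $\operatorname{Re}A_0\ge c(1+|z|)$ and $\operatorname{Re}B_0\ge c$. Consequently, for **every** rectangular matrix $V$,

$$\left\|\begin{pmatrix}A_0&V\\V^*&-B_0\end{pmatrix}^{-1}\right\|\le C. \tag{2.13}$$

Indeed, after multiplication by $\mathcal J$, the matrix being inverted has Hermitian part $\operatorname{diag}(\operatorname{Re}A_0,\operatorname{Re}B_0)$.

## 3. An initial bound

For $T$ disjoint from $S$ with $|T|\le2$, let

$$\Gamma^{(S)}_T(z)=\sup\|G^{(S)}_{TT}(z)\|.$$

If $T=\{i,\mu\}$ consists of a row and a column, the supremum is over all values of the entry $Y_{i\mu}$, with the other entries fixed. Otherwise no supremum is taken. Below, $|S|$ is bounded by an arbitrary fixed constant.

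**Lemma 4.** For fixed $p$ and $\gamma>0$, and for $-L\le E\le1$, we have $\|\Gamma_T^{(S)}(E+\mathrm i)\|_p\le C\theta^{-\gamma}$. Moreover, $\mathbb P(x_1<-L)\to0$.

*Proof.* By (2.1), moving from $\mathrm i$ to $E+\mathrm i$ costs a factor $C(1+L)^2$. So we take $z=\mathrm i$.

**Case (A).** Here $x_1\ge-L$ always. We need a small-ball bound. If $v$ is a vector of distinct entries of $X$ and $K\ge0$ is deterministic, then

$$\mathbb P(v^*Kv\le\operatorname{tr}K/16)\le C\exp(-c\operatorname{tr}K/\|K\|). \tag{3.1}$$

To see this, form $v'$ by resampling each coordinate with $|v_j|\le C_1$ from its law conditioned on that event. Given the positions and values of the other coordinates, $v$ and $v'$ are i.i.d. So the square of the probability in (3.1) is at most

$$\mathbb P\big(\|K^{1/2}(v-v')\|\le\tfrac12\sqrt{\operatorname{tr}K}\big).$$

The coordinates of $v-v'$ are independent, centered and bounded. By (UI), their variances are at least $1$ if $C_1$ is large. Talagrand's concentration inequality for convex Lipschitz functions now gives (3.1).

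Let $\mathsf H=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix}$ and $\mathsf G(k)=(\mathsf H-k)^{-1}$. For $\rho\le h\le1$, write

$$\operatorname{Im}\mathsf G(\mathrm ih)=K_I\oplus K_J,\qquad K_I=h(YY^*+h^2)^{-1},\qquad K_J=h(Y^*Y+h^2)^{-1}.$$

Then $\operatorname{tr}K_J=\operatorname{tr}K_I+(N-M)/h$. By interlacing, deleting one index changes either trace by at most $1/h$. We claim that

$$\mathbb P(\operatorname{tr}K_I\le cM)\le Ce^{-cMh}. \tag{3.2}$$

Choose an independent uniform subset $U\subset I$ of size $\lfloor Mh\rfloor$, and let $Y_i$ denote row $i$. Schur's formula, together with the inequality $(D^{-1})_{ii}\ge1/D_{ii}$ for $D>0$, gives

$$(K_I)_{ii}\ge\big(h+Y_iK_J^{(U)}Y_i^*\big)^{-1},\qquad i\in U.$$

Given $U$ and the rows outside $U$, these quadratic forms are independent with mean $\sigma^2\operatorname{tr}K_J^{(U)}$. By the inequalities of Markov and Hoeffding, more than half of them are at most ten times this mean, except with probability $Ce^{-cMh}$.

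If $\operatorname{tr}K_I\le M$, the mean is bounded, because $N-M\le2Nh$. In that case more than half of the $i\in U$ satisfy $(K_I)_{ii}\ge c_1$, for a constant $c_1\in(0,1)$. On the other hand, if $\operatorname{tr}K_I\le c_1M/10$, at most a tenth of all $i\in I$ satisfy this inequality. Given such a $Y$, they form a majority of $U$ with probability at most $Ce^{-cMh}$, by Hoeffding's inequality for sampling without replacement. This proves (3.2).

Let $T$ be a singleton or a row–column pair. By Schur's formula, $-\operatorname{Im}[\mathsf G^{(S)}_{TT}(\mathrm ih)^{-1}]$ is diagonal and does not depend on the entry inside $T$. Each diagonal entry is $h$ plus a quadratic form in $K_I^{(S\cup T)}$ or $K_J^{(S\cup T)}$. Since $Mh\ge d\to\infty$, (3.1) and (3.2) show that these entries are at least $c$, except with probability $Ce^{-cMh}$. When they are, $\sup\|\mathsf G^{(S)}_{TT}(\mathrm ih)\|\le C$. Taking $h=\lambda\rho$ and using (2.1), we obtain

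$$\mathbb P\big(\sup\|\mathsf G^{(S)}_{TT}(\mathrm i\rho)\|>C\lambda\big)\le Ce^{-c\lambda},\qquad 1\le\lambda\le1/\rho.$$

The norm never exceeds $1/\rho$, so all its moments are bounded. If $T\subset I$ or $T\subset J$, the block is $\mathrm i$ times a positive matrix, so its diagonal entries control it.

Finally, $H(\mathrm i)=D(\mathsf H-k)D$, where $k=\rho\sqrt{\phi^{-1}+\mathrm i}$ and $D=\operatorname{diag}((k/\rho)^{1/2},(k/\rho)^{-1/2})$. Both $\|D^{-1}\|$ and $\operatorname{dist}(k,\mathrm i\rho)$ are bounded. Hence $\|\Gamma_T^{(S)}(\mathrm i)\|_p\le C$.

**Case (B).** Let $Y'$ be $Y$ without the columns in $S\cup T$, and put $\ell=(\phi^{-1}-\lambda_{\min}(Y'Y'^*))_+$. For a column $v$ of $Y$,

$$e^{-vv^*}\le1-vv^*+\sum_j\min(1,|v_j|^2)\,vv^*.$$

The expectation of the last sum is diagonal, with entries at most $2\varepsilon/N+M\sigma^4\le3/N$. Iterating the Golden–Thompson inequality, as in [AW], gives

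$$\mathbb E\operatorname{tr}e^{-Y'Y'^*}\le M(1-\sigma^2+3/N)^{N-O(1)}\le CMe^{-1/\phi}.$$

So $\mathbb P(\ell>t)\le CMe^{-t}$. When no columns are removed, $x_1\ge-4\ell$. This proves $\mathbb P(x_1<-L)\to0$.

Now eliminate the indices of $J\setminus(S\cup T)$ from $H^{(S)}(\mathrm i)$ by Schur's formula, and call the result $\tilde H$. Its upper left block is a principal submatrix of $Y'Y'^*/\rho-\zeta$. That block has Hermitian part at least $-2\ell$. For a unit vector $v$, taking $\operatorname{Im}v^*\tilde Hv$ and $\operatorname{Re}v^*\mathcal J\tilde Hv$ gives

$$\rho\|v_I\|^2\le\|\tilde Hv\|,\qquad \rho\|v_J\|^2\le\|\tilde Hv\|+2\ell\|v_I\|^2.$$

Hence $\Gamma^{(S)}_T(\mathrm i)\le C(1+\ell)$, whose $L^p$ norm is $O(\log M)$. Since $\theta\le CM^{-1/3}$, the lemma follows. ∎

## 4. Resolvent bounds at small scales

For $T=\{i,\mu\}$, let $G_t$ and $g_t$ denote $G_{TT}$ and $g$ with $Y_{i\mu}$ replaced by $t$.

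**Proposition 5.** The following hold uniformly in $z\in\mathcal D$.

(a) $\|\Gamma_T^{(S)}\|_p\le C$ for each fixed $p$.

(b) W.o.p., $\Gamma^{(S)}_T\le C$ and $|A|\ge c(1+|z|)$.

(c) If $z\in\mathcal D_0$ and $T=\{i,\mu\}$, then w.o.p.

$$\sup_t\big(\|\operatorname{Im}G_t\|+u^{-1}|g_t-g^{(T)}|\big)\le\theta^{1/100}.$$

*Proof.* Let $\gamma=1/1000$. Suppose that on $\mathcal D\cap\{\eta\ge\eta_0\}$,

$$\|\Gamma_T^{(S)}\|_p\le C_{p,|S|}\,\theta^{-\gamma}\quad\text{for all fixed }p\text{ and }|S|. \tag{4.1}$$

We prove (a)–(c) on the same set. By (2.1), part (a) then gives (4.1) with $\eta_0\theta^\gamma$ in place of $\eta_0$. Lemma 4 starts the induction at $\eta_0=1$, and a bounded number of steps covers $\mathcal D$.

**Step 1: small entries.** Let $\kappa=\theta^{1/8}$ and $\hat Y_{i\mu}=Y_{i\mu}\mathbf 1_{|Y_{i\mu}|\le\kappa}$. Since $\varepsilon\le\kappa^8$,

$$\mathbb P(|Y_{i\mu}|>\kappa)+|\mathbb E\hat Y_{i\mu}|+\big|\mathbb E|\hat Y_{i\mu}|^2-\sigma^2\big|\le\frac{C\kappa^4}N,\qquad \mathbb E|\hat Y_{i\mu}|^p\le\frac{2\kappa^p}N\quad(p\ge4).$$

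Let $(v_a)$ be part of a row or column of $\hat Y$. Let $(c_a)$ be Hilbert-space-valued coefficients independent of it. Rosenthal's inequality gives

$$\Big\|\sum_ac_av_a\Big\|_p\le C\sigma\Big\|\Big(\sum_a\|c_a\|^2\Big)^{1/2}\Big\|_p+C\kappa\max_a\|c_a\|_p. \tag{4.2}$$

For a set $U$ of bounded size, write $G'=G^{(S\cup U)}$ and define

$$\mathcal E_U=\hat H_{U\bullet}G'\hat H_{\bullet U}-\sigma^2\operatorname{diag}(\operatorname{tr}G'_{JJ},\operatorname{tr}G'_{II}).$$

Here $\hat H$ is built from $\hat Y$, and the two blocks correspond to $U\cap I$ and $U\cap J$. We claim that

$$\|\mathcal E_U\|_p\le C\theta^{1/8-\gamma}. \tag{4.3}$$

An off-diagonal entry of $\mathcal E_U$ is a bilinear form in independent vectors. Two applications of (4.2) bound its $L^p$ norm by

$$C\sigma^2\big\|\|G'\|_{HS}\big\|_p+C\kappa\sigma\max_a\big\|\|G'e_a\|+\|G'^*e_a\|\big\|_p+C\kappa^2\max_{a,b}\|G'_{ab}\|_p.$$

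By (2.9), (2.10) and (4.1), this is at most $C(\sqrt u+\kappa^2)\theta^{-\gamma}$.

In a diagonal entry, the sum over $a\ne b$ is four times the average, over partitions of the indices into two classes, of such bilinear forms. It therefore obeys the same bound. The remaining sum $\sum_a(|v_a|^2-\sigma^2)G'_{aa}$ has norm at most $C\kappa^2\theta^{-\gamma}$, again by Rosenthal's inequality. This proves (4.3).

**Step 2: clusters of large entries.** On $(I\cup J)\setminus S$, join $j$ and $\nu$ when $|Y_{j\nu}|>\kappa$. Let $\mathcal T$ be the union of the components meeting $T$. It does not depend on the entry inside $T$.

For $U\supset T$, let $\mathcal C_U$ be the event that every vertex of $U$ is connected to $T$ within $U$. Counting spanning forests gives

$$\mathbb P(|\mathcal T|\ge|T|+k)\le\sum_{|U|=|T|+k}\mathbb P(\mathcal C_U)\le C_k\theta^{k/2}. \tag{4.4}$$

The event $\mathcal C_U$ is independent of $\mathcal E_U$. Hence, for each fixed $k$,

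$$\mathbb P(\|\mathcal E_{\mathcal T}\|>\theta^{1/9})\le C_k\theta^{k/2}+C_k\max_{|U|<|T|+k}\mathbb P(\|\mathcal E_U\|>\theta^{1/9}).$$

By (4.3), $\|\mathcal E_{\mathcal T}\|\le\theta^{1/9}$ w.o.p. By (4.4), $|\mathcal T|\le\theta^{-1/200}$ w.o.p. All entries joining $\mathcal T$ to the remaining indices are small. Therefore (2.6) and (2.8) give, w.o.p.,

$$(G^{(S)}_{\mathcal{TT}})^{-1}=\begin{pmatrix}A&Y_{\mathcal T}\\Y_{\mathcal T}^*&-B\end{pmatrix}+O(\theta^{1/9}), \tag{4.5}$$

where $Y_{\mathcal T}$ is the submatrix indexed by $\mathcal T$. This holds simultaneously for all values of the entry inside $T$, with $A$ and $B$ kept at their original values.

**Step 3: the scalar equation.** Take $S=\emptyset$ and write $P=M^{-1}\sum_i(1-G_{ii}A)$. If row $i$ has no large entry, then

$$|1-G_{ii}A|\le C|G_{ii}|(|\mathcal E_{\{i\}}|+u).$$

The rows are independent, so the proportion of rows with a large entry has $L^p$ norm at most $C(\theta^{1/2}+M^{-1/2})\le C\theta^{1/2}$. We bound their contribution by Cauchy–Schwarz and (4.1). Altogether,

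$$\|P\|_p\le C\theta^{1/8-2\gamma}+C\theta^{1/4-2\gamma}\le C\theta^{1/10}.$$

For $\eta\ge\theta^{1/20}$, (2.5), (2.11) and (2.12) give $\|Z-r\|_p\le C\theta^{1/20}$. For smaller $\eta$, they and (2.1) give

$$\|(Z-r)'\|_p\le\frac{\|\operatorname{Im}Z\|_p+|\operatorname{Im}r|}{\eta}\le C\,\frac{\eta^{1/2}+\theta^{1/20}}\eta.$$

Integrating down from height $\theta^{1/20}$ yields $\|Z-r\|_p\le C\theta^{1/40}$ in all cases. Now $A-A_0=Z-r$ and $A_0g-1=-P-(A-A_0)g$. Hence, w.o.p.,

$$|A-A_0|+|B-B_0|\le\theta^{1/50}.$$

**Step 4: conclusion.** Inserting this in (4.5) and using (2.13) shows that, w.o.p., $\|G^{(S)}_{\mathcal{TT}}\|\le C$ for all values of the entry inside $T$. This proves (b). Part (a) follows by using (4.1) and Cauchy–Schwarz on the exceptional event.

On $\mathcal D_0$ we have $|\operatorname{Im}A_0|+|\operatorname{Im}B_0|\le C\theta^{1/4}$. So, w.o.p., the imaginary parts of $(G_{\mathcal{TT}})^{-1}$ and of $G_{\mathcal{TT}}$ are $O(\theta^{1/50})$, uniformly in $t$. By (2.7),

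$$\sup_t|g_t-g^{(\mathcal T)}|\le Cu\,\theta^{1/50-1/200}.$$

As $t\to\infty$ we have $G_t\to0$, so $g_t\to g^{(T)}$, again by (2.7). This proves (c). ∎

## 5. Approximate loop equations

Fix $n\ge1$. Let $z=z_0,z_1,\dots,z_n$ lie in $\mathcal D_0$ or its complex conjugate, with $|\operatorname{Im}z_j|\asymp\eta$. For $1\le j\le n$, let $\Phi_j$ be a polynomial of degree at most two with coefficients $O(1/\theta)$. Put

$$F_j=\Phi_j(g(z_j)),\qquad F=\prod_{j=1}^nF_j,\qquad \Delta=\max_j\big(u|\Phi_j'(g(z_j))|+u^2|\Phi_j''|\big),$$

$$\mathcal F=\max_j|F_j|+\theta^{1/100}\Delta,\qquad \psi=\varepsilon+u+\max_{0\le j\le n}\big(|z_j|+|g(z_j)-1|\big).$$

Note that $\psi\ge c(u+\eta)\ge cd^{-1/2}$. Also $|q-1|+|A-1|+|B-1|\le C\psi$ at each $z_j$.

**Proposition 6.** There is a random variable $\Xi\ge0$ with all moments bounded such that, for each fixed $D$,

$$\begin{aligned}\bigg|\,\mathbb E\Big[\Big(P+\chi+\frac{2/\beta-1}{d}\,q'\Big)(z)\,F&+\frac2{\beta d^2}\sum_{j=1}^n\Phi_j'(g(z_j))\Big(\partial_{z_j}\frac{q(z)-q(z_j)}{z-z_j}\Big)\prod_{l\ne j}F_l\Big]\bigg|\\ &\le C\delta\,\mathbb E\big[\Xi\,\psi\,(\mathcal F+\Delta)\mathcal F^{n-1}\big]+C\theta^D.\end{aligned} \tag{5.1}$$

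*Proof.* **Step 1: integration by parts.** Let $\partial=\partial/\partial t$ if $\beta=1$, and $\partial=\partial/\partial\bar t$ if $\beta=2$. For a function $f$ of the entry $t=Y_{i\mu}$, put

$$\Lambda_{i\mu}f=N\,\mathbb E_{Y_{i\mu}}\big[Y_{i\mu}f(Y_{i\mu})-\sigma^2\partial f(Y_{i\mu})\big].$$

Let $\|f\|_{C^3}$ be the supremum over $t$ of all real derivatives of order at most three. Then

$$|\Lambda_{i\mu}f|\le C\varepsilon\|f\|_{C^3}+C\tau\phi^{-1/2}|\nabla^2f(0)|. \tag{5.2}$$

Indeed, $\Lambda_{i\mu}$ annihilates real-affine functions, so we may subtract the first-order Taylor polynomial at $0$. The remainder is $O(|\nabla^2f(0)||t|^2+\|f\|_{C^3}|t|^3)$ for $|t|\le1$, and $O(\|f\|_{C^3}|t|)$ for $|t|>1$. Since $\mathbb EY_{i\mu}=0$, its $\partial$-derivative has mean $O(\sigma^2\|f\|_{C^3})$. Now use $N\mathbb E|Y_{i\mu}|^3\mathbf 1_{|Y_{i\mu}|\le1}\le\tau\phi^{-1/2}$ and $N\sigma^4=1/M\le2\varepsilon$.

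We have $\sum_{i,\mu}Y_{i\mu}G_{\mu i}=M(1+\zeta g)$, and

$$\partial G_{\mu i}=-G_{\mu\mu}G_{ii}-\mathbf 1_{\beta=1}G_{\mu i}^2,\qquad \partial g(z_j)=-\frac{2}{\beta d}\big(R(z_j)^2Y\big)_{i\mu}.$$

By (2.3),

$$\frac{\sigma^2}{d}\operatorname{tr}WR^2=\frac{q'}d,\qquad \frac{\sigma^2}{Md}\operatorname{tr}WR(z)R(z_j)^2=\frac1{d^2}\,\partial_{z_j}\frac{q(z)-q(z_j)}{z-z_j}.$$

Together with (2.8), these identities show that the expectation on the left of (5.1) equals

$$\frac1{MN}\sum_{i,\mu}\mathbb E\big[\Lambda_{i\mu}(G_{\mu i}F)+\chi_{i\mu}F\big]. \tag{5.3}$$

We estimate each summand.

**Step 2: conditional estimates.** Fix $T=\{i,\mu\}$. Let $\mathbb E_T$ be expectation over row $i$ and column $\mu$. By (2.6),

$$G_t=(Q+V_t)^{-1},\qquad V_t=\begin{pmatrix}0&t\\\bar t&0\end{pmatrix},$$

where $Q$ does not depend on $t$. By (2.8), $\mathbb E_TQ=\operatorname{diag}(A^{(T)},-B^{(T)})$. Set

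$$\mathcal S=\sum_{j=0}^n\|\operatorname{Im}Q(z_j)\|,\qquad \omega=\sum_{j=0}^n\big(|Q_{i\mu}|+|Q_{\mu i}|+\eta|Q'_{i\mu}|+\eta|Q'_{\mu i}|\big)(z_j),$$

where primes denote $z$-derivatives. Then

$$\mathbb E_T\mathcal S\le C\psi^{(T)},\qquad \mathbb E_T\,\omega^2\le C\phi u\psi^{(T)}\le C\phi(\psi^{(T)})^2. \tag{5.4}$$

For the first bound, $\operatorname{Im}Q$ is semidefinite, so its norm is at most the absolute value of its trace. For the second, use $\mathbb E_T|Q_{i\mu}|^2=\sigma^4\|G^{(T)}_{JI}\|_{HS}^2$ and (2.10). Differentiation multiplies this block by $\rho R^{(T)}$, whose norm is at most $C/\eta$. The entry $Q_{\mu i}$ is treated in the same way.

Now work at $z=z_0$. Let $\mathcal L$ be the diagonal $2\times2$ matrix with entries

$$\mathcal L_{aa}=-\sum_{b\notin T}\Big(|H_{ab}|^2\mathbf 1_{|H_{ab}|\le1}-\mathbb E|H_{ab}|^2\mathbf 1_{|H_{ab}|\le1}\Big)G^{(T)}_{bb},\qquad a\in T.$$

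Put $\Xi_T=1+M^{-1}\sum_j|G^{(T)}_{jj}|^2+N^{-1}\sum_\nu|G^{(T)}_{\nu\nu}|^2$. Its moments are bounded by Proposition 5(a). We have

$$\mathbb E_T\mathcal L=0,\qquad \mathbb E_T\|\mathcal L\|^2\le C\varepsilon\,\Xi_T,\qquad \mathbb E_T\|Q-\mathcal J-\mathcal L\|\le C\psi^{(T)}\Xi_T. \tag{5.5}$$

The first two statements follow from independence. For the third, $Q-\mathcal J-\mathcal L$ is the sum of three parts:

- $\mathbb E_TQ-\mathcal J$, which is $O(\psi^{(T)})$.
- The centered diagonal terms with $|H_{ab}|>1$, whose conditional $L^1$ norm is $O(\varepsilon\Xi_T)$.
- The terms involving two distinct entries of $Y$. By (2.10), their conditional $L^2$ norm is at most $C\sigma^2\|G^{(T)}\|_{HS}\le C(\Xi_T/d+u\psi^{(T)})^{1/2}$.

**Step 3: the main term.** Let

$$\mathcal K_t=(\mathcal J+V_t)^{-1}=\frac{\mathcal J+V_t}{1+|t|^2}.$$

Write $F_t$ for $F$ with $Y_{i\mu}=t$, and put

$$f(t)=(G_t)_{\mu i}F_t,\qquad f_0(t)=(\mathcal K_t-\mathcal K_t\mathcal L\mathcal K_t)_{\mu i}\,F^{(T)}.$$

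The function $f_0$ is odd, so $\nabla^2f_0(0)=0$. We have $(\mathcal K_t)_{\mu i}=\bar t/(1+|t|^2)$, whose $\partial$-derivative is $1+O(|t|^2)$. Since $\mathbb E_T\mathcal L=0$,

$$\mathbb E\Lambda_{i\mu}f_0=\big(-\chi_{i\mu}+O(1/M)\big)\,\mathbb EF^{(T)}. \tag{5.6}$$

Note that $1/M\le C\delta\psi^{(T)}$.

**Step 4: the remainder.** Let $\Omega$ be the event that $\Gamma_T\le C$ and the bound of Proposition 5(c) hold at every $z_j$. It holds w.o.p. and does not depend on $Y_{i\mu}$. We first work on $\Omega$.

The $C^3$ norms of $G_t$ and $\mathcal K_t$ are bounded. The resolvent identity gives

$$\|G_t-\mathcal K_t\|_{C^3}\le C\min(1,\|Q-\mathcal J\|),$$

$$G_t-\mathcal K_t+\mathcal K_t\mathcal L\mathcal K_t=-\mathcal K_t(Q-\mathcal J-\mathcal L)G_t-\mathcal K_t\mathcal L(G_t-\mathcal K_t).$$

Considering $\|\mathcal L\|\le1$ and $\|\mathcal L\|>1$ separately, we obtain

$$\|G_t-\mathcal K_t+\mathcal K_t\mathcal L\mathcal K_t\|_{C^3}\le C\big(\|Q-\mathcal J-\mathcal L\|+\|\mathcal L\|^2\big). \tag{5.7}$$

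Next, $g_t-g^{(T)}=-d^{-1}\partial_z\log\det(Q+V_t)$. Its $t$-derivatives are $d^{-1}\partial_z$ of traces of products of $G_t$ and constant matrices. By (2.1), they are $O(u\|\operatorname{Im}G_t\|)$. Also $\|\operatorname{Im}G_t\|\le\Gamma_T^2\|\operatorname{Im}Q\|$. With (2.7) and Proposition 5(c), this gives, at each $z_j$,

$$\|g_t-g^{(T)}\|_{C^3}\le Cu\min(\mathcal S,\theta^{1/100}).$$

Thus each factor of $F_t$ has $C^3$ norm at most $C\mathcal F^{(T)}$. It differs from the corresponding factor of $F^{(T)}$ by at most $C\mathcal S\Delta^{(T)}$ in this norm. Put $\mathcal W=(\mathcal F+\Delta)\mathcal F^{n-1}$. Telescoping the product yields

$$\|F_t-F^{(T)}\|_{C^3}\le C\mathcal S\,\mathcal W^{(T)}. \tag{5.8}$$

At $t=0$, the off-diagonal entries of $G_0$ are $-Q_{i\mu}\det G_0$ and $-Q_{\mu i}\det G_0$. They are $O(\omega)$, and their $z$-derivatives are $O(\omega/\eta)$. Hence $|\nabla g_t|\le Cu\omega$ at $t=0$. Every term of $\nabla^2(G_t)_{\mu i}$ contains an off-diagonal entry of $G_t$. The product rule therefore gives

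$$|\nabla^2f(0)|\le C\omega\,\mathcal W^{(T)}. \tag{5.9}$$

By (5.2) and (5.7)–(5.9), on $\Omega$,

$$|\Lambda_{i\mu}(f-f_0)|+\chi_{i\mu}|F-F^{(T)}|\le C\Big[\varepsilon\big(\|Q-\mathcal J-\mathcal L\|+\|\mathcal L\|^2+\mathcal S\big)+\tau\phi^{-1/2}\omega\Big]\mathcal W^{(T)}.$$

By (5.4) and (5.5), the $\mathbb E_T$-expectation of the right side is at most $C\delta\,\Xi_T\psi^{(T)}\mathcal W^{(T)}$.

Off $\Omega$, bound $\|f\|_{C^3}$ and $\|f_0\|_{C^3}$ separately, and keep the factor $\omega$ in $\nabla^2f(0)$. The left side is then at most

$$\theta^{-C}\Big(1+\max_j\big(\Gamma_T+|g^{(T)}|\big)(z_j)\Big)^C\big(1+\|\mathcal L\|+\phi^{-1/2}\omega\big).$$

The last factor has $L^2$ norm at most $\theta^{-C}$. By Hölder's inequality and Proposition 5(a), $\Omega^c$ contributes $O(\theta^D)$.

Finally, $\psi^{(T)}\mathcal W^{(T)}\le C\psi\mathcal W$ on $\Omega$, and $\Omega^c$ again contributes $O(\theta^D)$. Combining these bounds with (5.3) and (5.6) proves (5.1), with $\Xi$ the average of the $\Xi_T$. ∎

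## 6. Sharp moment bounds and absence of outliers

Put $\tilde P=P+\chi$ and $\hat r=r(z+\chi)$.

**Proposition 7.** For $z\in\mathcal D_0$ and fixed $p$,

$$\|\tilde P\|_p\le C(\delta+u)(\delta+u+|\hat r|),\qquad \|g-1\|_p\le C(\delta+u+|\hat r|).$$

*Proof.* By (2.11), $|z|\le\varepsilon+C|\hat r|$. So (2.5) gives

$$Z^2=\hat r^2+e,\qquad |e|\le C\big(|\tilde P|+\varepsilon^2+\varepsilon|\hat r|\big). \tag{6.1}$$

Let $p$ be even, and set

$$m=\|\tilde P\|_p,\qquad \Pi=\delta+u+|\hat r|+\sqrt m,\qquad \Upsilon=u\|\operatorname{Im}Z\|_p+\delta\Pi.$$

By (6.1), $\|Z\|_{2p}\le C\Pi$. By (2.4), $|g-1|\le|Z|+|z|(1+|g|)$, so $\|g-1\|_{2p}\le C\Pi$ as well.

Apply Proposition 6 with $n=p-1$, $z_j\in\{z,\bar z\}$ and $F=\tilde P^{p/2-1}\overline{\tilde P}{}^{\,p/2}$. Since $\partial P/\partial g=-2Z$, we have

$$\|\psi\|_{2p}\le C\Pi,\qquad \|\Delta\|_p\le Cu\Pi,\qquad \|\mathcal F\|_p\le m+C\theta^{1/100}u\Pi.$$

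From (2.3),

$$\frac{|q'|}d\le u|\operatorname{Im}Z|,\qquad \frac1{d^2}\Big|\partial_{z_j}\frac{q(z)-q(z_j)}{z-z_j}\Big|\le u^2|\operatorname{Im}Z|.$$

Hölder's inequality now gives

$$m^p\le C\Upsilon\,(m+u\Pi)\,(m+\theta^{1/100}u\Pi)^{p-2}+C\theta^{10p}.$$

Since $\theta^{10}\le C(\varepsilon^2+\theta^{1/100}u^2)$, it follows that

$$m\le C\big(\Upsilon+\sqrt{\Upsilon u\Pi}+\theta^{1/100}u\Pi\big). \tag{6.2}$$

As $\Upsilon\le C(\delta+u)\Pi$, we get $m\le C(\delta+u)\Pi$. By the definition of $\Pi$, this forces $\Pi\le C(\delta+u+|\hat r|)$. Both claims follow. ∎

Write $\hat y_k=y_k-d^{2/3}\chi=-d^{2/3}(x_k+\chi)$.

**Proposition 8.** If $\delta\le d^{-1/3}$, then $\limsup_N\mathbb P(\hat y_1\ge K_0)\le C/K_0$ for $K_0\ge1$.

*Proof.* Here $\theta\asymp d^{-1/3}$. For $1\le K\le d^{2/3}(L-\chi)$, take

$$z=-\chi-Kd^{-2/3}+\mathrm iK^{-1/10}d^{-2/3}.$$

For large $N$ we have $K\le d$, so $z\in\mathcal D_0$. Also $u=K^{1/10}d^{-1/3}$. By (2.11),

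$$\delta\le K^{-1/10}u,\qquad u\le CK^{-2/5}|\hat r|,\qquad |\operatorname{Im}\hat r|\le CK^{-1/5}u.$$

In the notation of the preceding proof, $\Pi\le C|\hat r|$ and $m\le Cu|\hat r|$. By (2.12) and (6.1),

$$\|\operatorname{Im}Z\|_p\le|\operatorname{Im}\hat r|+Cm/|\hat r|+C\delta. \tag{6.3}$$

This is $O(u)$, so $\Upsilon\le CK^{-1/10}u|\hat r|$. Insert this bound in (6.2), use $\theta^{1/100}\le CK^{-1/300}$, and return to (6.3). The result is

$$\|\operatorname{Im}Z\|_p+m/|\hat r|\le CuK^{-1/300}. \tag{6.4}$$

Now $g=(1+\chi-\tilde P)/A$ and $|\operatorname{Im}A|\le2|\operatorname{Im}Z|$. By Proposition 5(b), $|A|\ge c(1+|\hat r|)$ w.o.p. Therefore, w.o.p.,

$$\operatorname{Im}g\le C\big(|\operatorname{Im}Z|+|\tilde P|/|\hat r|\big).$$

On the other hand, if some $x_k$ lies within $\eta$ of $E$, then $\operatorname{Im}g\ge u/2$. Markov's inequality and (6.4) with $p=900$ give

$$\mathbb P\big(\exists k:\ |\hat y_k-K|\le K^{-1/10}\big)\le CK^{-3}+C\theta^9\le CK^{-3}.$$

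Cover $[K_0,d^{2/3}(L-\chi)]$ by such intervals, using $O(j^{1/10})$ of them for each $[j,j+1]$. Their probabilities sum to at most $C/K_0$. Lemma 4 excludes $\hat y_1>d^{2/3}(L-\chi)$ with probability tending to one. ∎

## 7. Proofs of the theorems

**Proof of Theorem 1.** Every subsequence has a further subsequence satisfying (A) or (B), so we may assume one of them. We have $\delta=o(d^{-1/3})$. Put $z(w)=-\chi-d^{-2/3}w$ and

$$s_N(w)=d^{1/3}\big(1-g(z(w))\big)=d^{1/3}+\sum_k\frac1{\hat y_k-w}.$$

Let $w$ range over a compact subset of $\mathbb C\setminus\mathbb R$. For large $N$, $z(w)$ or its conjugate lies in $\mathcal D_0$. Moreover $u\asymp|\hat r|\asymp d^{-1/3}$ and $d^{1/3}z(w)\to0$. By Proposition 7, all moments of $s_N(w)$ are bounded. By (2.3) and (2.5),

$$d^{2/3}(P+\chi)=s_N(w)^2-w+o(1),\qquad d^{1/3}(1-q)=s_N(w)+o(1)$$

in every $L^p$, locally uniformly in $w$. By Cauchy's formula, the second relation also holds for derivatives and divided differences in $w$.

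Apply Proposition 6 with $z_j=z(w_j)$ and $\Phi_j(g)=d^{1/3}(1-g)$. For the case $n=0$ of (1.2), use the single polynomial $\Phi_1=1$. Then $\mathcal F$, $\Delta$ and $d^{1/3}\psi$ have bounded moments. Multiply (5.1) by $d^{2/3}$. The expectation on the left becomes that in (1.2), up to $o(1)$. The right side is $O(d^{1/3}\delta)+o(1)=o(1)$.

Theorem BH shows that $\sum_k\delta_{\hat y_k}$ converges vaguely in law to the Airy$_\beta$ process. By Proposition 8, no point escapes to $+\infty$. The limit has a largest point and infinitely many points, so the $k$ largest points converge jointly. ∎

**Proof of Theorem 3.** We are in case (A), with $d\asymp N-M$ and

$$\chi=\varepsilon\asymp\mathbb E\big[|\xi|^2\min(1,|\xi|^2/N)\big]\to0.$$

(a) Condition (1.1) says that $d^{2/3}\chi\to0$. For each fixed $K$, Cauchy–Schwarz gives

$$\tau\le KM^{-1/2}+\big(2\varepsilon\,\mathbb E|\xi|^2\mathbf 1_{|\xi|>K}\big)^{1/2}.$$

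Consequently,

$$\delta^2=o(\chi+d^{-2/3}). \tag{7.1}$$

If $d^{2/3}\chi\to b\in[0,\infty)$ along a subsequence, Theorem 1 applies and gives $y_1\Rightarrow\mathfrak a_1+b$. This proves sufficiency and shows that the limit is not $TW_\beta$ when $b>0$.

It remains to treat a subsequence with $d^{2/3}\chi\to\infty$. Fix $w$ with $\operatorname{Im}w>0$ and take $z=\chi(w-1)$. Since $\theta^2=o(\chi)$ and $\chi\le\theta$, we have $z\in\mathcal D_0$ for large $N$. Also $|\hat r|\asymp\sqrt\chi$, and $\delta+u=o(\sqrt\chi)$ by (7.1). Proposition 7 and (2.5) give $(g-1)^2/\chi\to-w$ in probability. Since $\operatorname{Im}g>0$,

$$\chi^{-1/2}\operatorname{Im}g(\chi(w-1))\to\operatorname{Re}\sqrt w\quad\text{in probability}. \tag{7.2}$$

If $x_1\ge-\chi/4$, a termwise comparison in (2.3) gives

$$\operatorname{Im}g(-\chi/2+\mathrm i\chi/100)\le\tfrac{17}{100}\operatorname{Im}g(-\chi/2+\mathrm i\chi).$$

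After division by $\sqrt\chi$, (7.2) shows that the left side tends to a limit above $0.7$ and the right side to a limit below $0.2$. Hence $\mathbb P(y_1>d^{2/3}\chi/4)\to1$, so $y_1$ is not tight. This proves necessity.

For the remaining statements, suppose $\mathbb P(|\xi|>t)=o(t^{-\alpha})$ with $2<\alpha<4$. Integrating the tail gives

$$\mathbb E|\xi|^2\mathbf 1_{|\xi|>t}=o(t^{2-\alpha}),\qquad \mathbb E|\xi|^k\mathbf 1_{|\xi|\le t}=o(t^{k-\alpha})\quad(k>\alpha). \tag{7.3}$$

With $\alpha=10/3$, this implies (1.1). Conversely, if $N-M\asymp N$, then (1.1) gives $N^{5/3}\,\mathbb P(|\xi|>\sqrt N)\to0$. By monotonicity, $t^{10/3}\,\mathbb P(|\xi|>t)\to0$.

(b) With $\alpha=8/3$, (7.3) gives $\varepsilon+\tau=o(N^{-1/3})$. Since $d\le N$, Theorem 1 applies. ∎
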